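\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tB}{\tilde B}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\End}{End}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}

\begin{document}

\title[Collapsing and an obstruction to Einstein metrics]{Collapsing and an obstruction to Einstein metrics in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

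\begin{abstract}
We prove that if a closed Einstein 4-manifold $M$ maps to a closed hyperbolic 3-manifold $Y$, nontrivially on real cohomology of degree 3, then the Cheeger constant of $Y$ times its volume is at most a universal multiple of $\chi(M)$. This excludes Einstein metrics on some manifolds which satisfy the strict Hitchin--Thorpe inequality and have vanishing simplicial volume, minimal entropy and Seiberg--Witten invariants. The proof rests on a sharp bound for the part of an Einstein 4-manifold which is collapsed along circles.
\end{abstract}

\maketitle

\section*{Introduction}

Let $(M^4,g)$ be a closed connected Einstein manifold. For a suitable norm on curvature tensors, the Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
8\pi^2\chi(M)=\int_M|\Rm|^2 .
\end{equation}
The known obstructions to the existence of $g$ come from lower bounds for the right hand side, in terms of the signature \cite{Hit74}, of the simplicial volume or the minimal entropy \cite{Gro82,Sam98,Kot12}, or of Seiberg--Witten theory \cite{LeB96}. See \cite{LeB26} for a recent survey. A basic question in the existence problem is whether there are other obstructions. A test case is
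\begin{equation}\label{eq:ex}
M=(S^1\times Y)\,\#\,k(S^2\times S^2),\qquad k\geq2,
\end{equation}
where $Y$ is a closed oriented 3-manifold. Here $\chi(M)=2k$ and all the invariants just listed vanish, whatever $Y$ is.

In this article we give an obstruction which applies to such manifolds. Denote by $h(Y)$ the Cheeger constant of $Y$, that is, the infimum of $\mathrm{Area}(\partial U)/\Vol(U)$ over the domains $U$ with at most half the volume of $Y$.

\begin{theo}\label{theo:1}
There is a universal constant $C$ with the following property. Let $M$ be a closed connected Einstein 4-manifold, and $Y$ a closed connected hyperbolic 3-manifold. If some continuous map $f:M\to Y$ is nonzero on $H^3(Y,\R)$, then
\[ h(Y)\Vol(Y)\leq C\chi(M). \]
\end{theo}

The product $h(Y)\Vol(Y)$ tends to infinity along the congruence covers of an arithmetic manifold. So for every $k$, infinitely many of the manifolds \eqref{eq:ex} have no Einstein metric. The summand $k(S^2\times S^2)$ can be replaced by any fixed closed 4-manifold, and the obstruction depends only on the homotopy type (proposition \ref{prop:ex}). To our knowledge, these are the first examples which satisfy the strict Hitchin--Thorpe inequality and are detected neither by entropy nor by gauge theory.

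The difficulty is that a bound on $\chi(M)$ does not prevent collapsing. Indeed, Dehn filling produces infinitely many Einstein 4-manifolds with the same Euler characteristic \cite{And06,Bam12}. Cheeger and Tian \cite{CheTia06} proved that, outside a number of unit balls controlled by $\chi(M)$, the metric is collapsed with bounded curvature. But this leaves the size of the collapsed part uncontrolled: it could be a bundle of very short circles over a 3-manifold large enough to account for $Y$.

Our second result bounds the width of such a 3-manifold. We write $\cH^3_\infty(U)$ for the 3-dimensional Hausdorff content of $U$, the infimum of $\sum r_j^3$ over the coverings of $U$ by balls of radii $r_j$. It is small on the balls which are collapsed to dimension at most 2.

\begin{theo}\label{theo:2}
For each $\delta>0$ there is a constant $C(\delta)$ with the following property. Let $(M^4,g)$ be closed and connected, with $\Ric=-3g$. Then for every $t>0$, the set of points $x$ such that
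\[ t\leq\Vol B(x,1)\leq2t,\qquad \cH^3_\infty(B(x,1))\geq\delta, \]
is covered by at most $C(\delta)\chi(M)$ balls of radius $1$.
\end{theo}

The point is that the bound does not depend on $t$. It is optimal both in $t$ and in $\chi(M)$, as one sees on a product of two hyperbolic surfaces, one thick and the other pinched along a pants decomposition.

Let us indicate the idea of the proof. Where $M$ is collapsed along a circle of length $\ell$, the Einstein equation gives $\Delta\log\ell\geq3$ up to a small error. Inequalities of this kind go back to Bochner, and were used for collapsed manifolds by Rong \cite{Ron98} and by Naber and Tian \cite{NabTia18}. They imply that the volume decays as one goes deeper into the thin part. Theorem \ref{theo:2} requires that it decay at least as fast as $\ell$, with no loss in the exponent. We obtain this rate by applying a second Bochner formula to the logarithm of a Green potential. For Einstein manifolds with a cocompact group of isometries, an argument combining these two formulas is due to B\"ohm and Lafuente \cite{BohLaf23}. In our situation the symmetries are only approximate, their number varies from point to point, and the errors must remain bounded over regions of arbitrary length.

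Two limitations should be noted. The constants come from compactness arguments and are not explicit. Also, we do not know whether the factor $h(Y)$ can be removed from theorem \ref{theo:1}.

Section \ref{sec:loops} studies the short loops of the thin part. In section \ref{sec:spectrum} we bound from below the spectrum of the Laplacian there, which gives a first volume estimate. That estimate is not sharp, but it controls the regions where the shortest loop is ambiguous, and section \ref{sec:entropy} uses it to prove theorem \ref{theo:2}. We deduce theorem \ref{theo:1} in section \ref{sec:obstruction}, and give examples in section \ref{sec:examples}.

\section{Short loops in the thin part}\label{sec:loops}

In sections \ref{sec:loops} to \ref{sec:entropy}, $(M^4,g)$ is closed and connected with $\Ric=-3g$, and $\chi=\chi(M)$. The letters $C$ and $c$ denote positive universal constants, and $\Delta=\tr\nabla^2$. Since $|\Rm|\geq c$, we have $\chi\geq1$.

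We measure the local volume by
\[ v(x)=\int_M e^{-\frac{16}5d(x,y)}\,dy . \]
Since $\frac{16}5>3$, the Bishop--Gromov inequality gives the first of the two estimates
\begin{equation}\label{eq:v}
c\Vol B(x,1)\leq v(x)\leq C\Vol B(x,1),\qquad |\nabla\log v|\leq\tfrac{16}5 ,
\end{equation}
and the second is immediate. In particular $v\leq C$.

The regularity theorem of Cheeger and Tian \cite[Theorem 0.8]{CheTia06} provides a universal $\eps_0>0$ such that $\int_{B(x,1)}|\Rm|^2\leq\eps_0$ implies $|\Rm|\leq C$ on $B(x,\frac12)$. It requires no lower bound on the volume. Let $\eps\leq\eps_0$ be a small parameter, which will be fixed in section \ref{sec:spectrum}; until then our constants do not depend on it. Let $E$ consist of the points $x$ with $\int_{B(x,1)}|\Rm|^2\geq\eps$, together with one arbitrary point, and put
\[ \rho=d(\cdot,E). \]
Outside $E$ we have $|\Rm|\leq C$ and $v\leq C\eps$. By elliptic regularity, each derivative of the curvature is bounded on $\{\rho\geq\frac12\}$.

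By \eqref{eq:GB}, a maximal $2$-separated subset $\{x_j\}$ of $E$ has at most $C\chi/\eps$ points. We have $v^{-1}\leq v(x_j)^{-1}e^{\frac{16}5d(x_j,\cdot)}$ and $7-\frac{16}5\geq\frac{16}5$, so $\int v^{-1}e^{-7d(x_j,\cdot)}\leq1$. Summing over $j$,
\begin{equation}\label{eq:nearE}
\int_M v^{-1}e^{-7\rho}\leq C\eps^{-1}\chi .
\end{equation}

\subsection*{Local covers}
We use the standard description of a region of bounded curvature, see \cite{BusKar81,CheFukGro92}. Fix a small universal $r<10^{-3}$. For $\rho(x)\geq1$, let $\tB_j\subset T_xM$ be the ball of radius $jr$, and let $\varpi=\exp_x$. On $\tB_{200}$ the metric $\varpi^*g$ is uniformly equivalent to the Euclidean one, has bounded derivatives of all orders, and the balls $\tB_j$ are convex.

Let $\Gamma_x$ be the finite set of isometric maps $\gamma:\tB_{50}\to\tB_{100}$ with $\varpi\circ\gamma=\varpi$ and $\gamma(0)\in\tB_{50}$. Only the identity has a fixed point, and two points of $\tB_{25}$ with the same image in $M$ are related by a unique element. Products and inverses are defined as long as the origin stays in $\tB_{50}$.

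Suppose that $y\in\tB_{20}$ and $d(y,\gamma y)<r$. Let $\mathsf c:[0,1]\to\tB_{21}$ be the geodesic from $y$ to $\gamma y$, and let $A$ be $d_y\gamma$ followed by parallel transport back along $\mathsf c$. We put
\[ \xi_y(\gamma)=(\dot{\mathsf c}(0),A-1)\in T_y\oplus\End T_y,\qquad |\gamma|_y=|\xi_y(\gamma)|, \]
and omit the index when $y=0$. The vector $\xi_y(\gamma)$ depends only on the geodesic loop $\varpi\circ\mathsf c$, whose holonomy is $A^{-1}$. Every geodesic loop of length less than $r$ at $\varpi(y)$ arises in this way.

An isometry is recovered from its 1-jet through the exponential map. Hence
\begin{equation}\label{eq:jet}
c|\gamma|_y\leq\|\gamma-\id\|_{C^1(\tB_1)},\qquad \|\gamma-\id\|_{C^m(\tB_{40})}\leq C_m|\gamma|_y .
\end{equation}
By the chain rule, it follows that whenever $\sum|\gamma_j|\leq c$,
\begin{equation}\label{eq:prod}
\Big|\xi_y(\gamma_1\cdots\gamma_m)-\sum_j\xi_y(\gamma_j)\Big|\leq C\Big(\sum_j|\gamma_j|\Big)^2 .
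\end{equation}

Let $n_j$ be the number of $\gamma\in\Gamma_x$ with $\gamma(0)\in\tB_j$. A point of $B(x,r)$ has at most $n_2$ preimages in $\tB_1$, and at least $n_j$ in $\tB_{j+1}$. Therefore
\begin{equation}\label{eq:count}
c/v(x)\leq n_2\leq n_{10}\leq C/v(x).
\end{equation}
Cut the set of possible 1-jets into finitely many small pieces, and form the quotients $\gamma^{-1}\gamma'$ in the most populated piece. This shows that for each small $\tau>0$,
\begin{equation}\label{eq:count2}
\#\{\gamma\in\Gamma_x:|\gamma|\leq\tau\}\geq c(\tau)/v(x).
\end{equation}
So for $\eps$ small we can define on $\{\rho\geq1\}$ the function
\[ L(x)=\min\{|\gamma|:\gamma\in\Gamma_x,\ \gamma\neq\id\}, \]
and $L$ tends to $0$ with $v$. If $\gamma$ realizes the minimum, its first $c/L(x)$ powers are distinct by \eqref{eq:prod}. Together with \eqref{eq:count} and \eqref{eq:jet}, this gives for $\rho(x)\geq2$
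\begin{equation}\label{eq:L}
v(x)\leq CL(x),\qquad cL(x)\leq L\leq CL(x)\ \text{ on }B(x,20r).
\end{equation}

We also fix a maximal $\frac r2$-separated set $\{x_\alpha\}$ in $M$ and a smooth partition of unity $(\varphi_\alpha)$ subordinate to the balls $B(x_\alpha,r)$. This covering has bounded multiplicity. We can assume that $|\nabla\varphi_\alpha|\leq C$ on $M$, and that the $\varphi_\alpha$ are bounded in $C^3$ on $\{\rho\geq2\}$: there one smooths cutoffs of the distance by convolution in the tangent spaces.

\subsection*{Limits}
A \emph{collapsing sequence} is a sequence of pointed manifolds $(M_i,x_i)$ as above, with $\rho(x_i)\geq2$ and $v_i=v(x_i)\to0$. The parameter $\eps$ may depend on $i$. We write $\Gamma_i=\Gamma_{x_i}$ and $L_i=L(x_i)$, identify the tangent spaces with $\R^4$, and pass to subsequences freely.

The lifted metrics converge smoothly to an Einstein metric, which is real analytic. If $t_i\to0$ and $\gamma_i\in\Gamma_i$ satisfies $|\gamma_i|=O(t_i)$, then by \eqref{eq:jet} a subsequence of $(\gamma_i-\id)/t_i$ converges smoothly to a Killing field $X$, and
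\[ \xi_y(\gamma_i)/t_i\longrightarrow(X(y),\nabla X(y)). \]
We may assume that the sets $\{\xi(\gamma)/L_i\}$ converge as closed subsets of Euclidean space. Their limit is the set of 1-jets of a set $\Lambda$ of Killing fields on $\tB_{40}$.

\begin{lemm}\label{lemm:lattice}
The set $\Lambda$ is a nonzero discrete additive group of commuting Killing fields. If $\sigma$ is a limit of elements $\sigma_i\in\Gamma_i$ with $\sigma_i(0)\in\tB_{10}$, then $\sigma^*$ is an automorphism of $\Lambda$.
\end{lemm}
\begin{proof}
It is a group by \eqref{eq:prod}, and the least norm of a nonzero element is $1$. Let $X,X'\in\Lambda$ come from $\gamma_i,\gamma_i'$. By \eqref{eq:prod} their commutator has norm $O(L_i^2)<L_i$, so it is trivial. Since $(\gamma_i\gamma_i'-\gamma_i'\gamma_i)/L_i^2$ converges to $[X',X]$, the fields commute. Finally, conjugation by $\sigma_i^{\pm1}$ changes the norms of small elements by bounded factors, by \eqref{eq:jet}. So $\sigma^*$ and its inverse send $\Lambda$ into itself.
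\end{proof}

The next lemma says that $L$ is comparable to $v$ unless the collapse is to dimension at most 2.

\begin{lemm}\label{lemm:content}
If $\rho(x)\geq3$ and $\cH^3_\infty(B(x,1))\geq\delta$, then $L(x)\leq C(\delta)v(x)$.
\end{lemm}
\begin{proof}
The ball $B(x,1)$ is covered by boundedly many balls of radius $r$, and $v/L$ varies on it by a bounded factor. So it is enough to take a collapsing sequence with $v_i/L_i\to0$ and to prove that $\cH^3_\infty(B(x_i,r))\to0$ along a subsequence.

Let $\gamma_i$ realize $L_i$, and consider its powers $\gamma_i^m$ with $|m|\leq c/L_i$. Let $\gamma_i'$ be an element of least norm $L_i'\geq L_i$ which is not one of these powers. By \eqref{eq:count2} and $v_i/L_i\to0$, it exists and $L_i'\to0$. Let $X$ and $X'$ be the limits of $(\gamma_i-\id)/L_i$ and $(\gamma_i'-\id)/L_i'$. Their 1-jets at the origin have norm $1$.

These two fields are independent. Otherwise we may assume $X'=X$. If $m$ is the integer nearest to $L_i'/L_i$, then \eqref{eq:prod} gives
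\[ |\gamma_i'\gamma_i^{-m}|\leq\tfrac12L_i+o(L_i')<L_i' . \]
Hence $\gamma_i'\gamma_i^{-m}$ is a power of $\gamma_i$, of exponent $O(L_i'/L_i)$, and so is $\gamma_i'$. This is a contradiction.

The pseudodistances $d(\varpi y,\varpi y')$ converge uniformly to a Lipschitz pseudodistance $d_\infty$ on $\tB_3$. The flows of $X$ and $X'$ are limits of powers of $\gamma_i$ and $\gamma_i'$, so $d_\infty$ vanishes along their integral curves. We claim that $\tB_2$ has zero 3-dimensional Hausdorff measure for $d_\infty$.

Two independent Killing fields cannot be collinear on an open set, so the analytic set $Z=\{X\wedge X'=0\}$ has Lebesgue measure zero. Near a point outside $Z$, every point is at $d_\infty$-distance zero from a point of a fixed surface transverse to $X$ and $X'$. Thus the complement of $Z$ is negligible. Near a point where $X\neq0$, every point is at distance zero from a point of a hypersurface transverse to $X$. By Fubini's theorem, this hypersurface can be chosen to meet $Z$ in a set of 3-dimensional measure zero. Finally, the zero set of $X$ has dimension at most 2. This proves the claim.

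The closure of $\tB_1$ is therefore covered by finitely many open $d_\infty$-balls with $\sum r_j^3$ arbitrarily small. For large $i$, the corresponding balls of $M_i$ cover $B(x_i,r)$.
\end{proof}

\subsection*{The shortest loop}
When $L$ is much smaller than $\sqrt v$, the loop realizing $L$ is unambiguous, and its length satisfies precise estimates.

\begin{lemm}\label{lemm:ell}
There is a universal $K_0$ with the following property. Suppose $\rho(x)\geq2$ and $v(x)\geq K_0L(x)^2$. Then at each point of $B(x,r)$ the loop realizing $L$ is unique up to orientation. Its length $\ell\leq L$ is a smooth function on $B(x,r)$, and
\begin{gather}
\Delta\log\ell\geq3-CL\geq2,\label{eq:ell1}\\
|\langle\nabla\log\ell,\nabla u\rangle|(y)\leq\sup_{B(y,\ell(y))}|\nabla^2u|\quad\text{for all }u\in C^2(M),\label{eq:ell2}\\
\int_{B(x,r)}|\log\ell-\log L(x)|\leq Cv(x).\label{eq:ell3}
\end{gather}
\end{lemm}
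Note that $\nabla\log\ell$ itself need not be bounded, since the loop may come from a screw motion with a very small translation part.
\begin{proof}
Let $\gamma$ realize $L(x)$. By \eqref{eq:jet}, an element $\gamma'$ realizing $L$ at a point $y\in\tB_{20}$ satisfies $|\gamma'|\leq C_1L(x)$, with $C_1$ universal. We claim that for $K_0$ large, $\gamma'=\gamma^m$ with $|m|\leq C_1$.

If not, there is a collapsing sequence with $v_i/L_i^2\to\infty$, and counterexamples $\gamma_i,\gamma_i'$ with limits $X,X'\in\Lambda$. Here $X$ is a shortest vector of $\Lambda$. If $X'$ is proportional to $X$, then $X'=mX$ with $m$ an integer, and $\gamma_i'\gamma_i^{-m}$ has norm $o(L_i)$, hence is trivial. So $X$ and $X'$ are independent. Then by \eqref{eq:prod} there is $\tau>0$ such that the elements $\gamma_i^a\gamma_i'^b$ with $0\leq a,b\leq\tau/L_i$ are distinct. Now \eqref{eq:count} gives $v_i=O(L_i^2)$, a contradiction.

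We have $|\gamma^m|_y=|m||\gamma|_y+O(L^2)$ and $L^2\leq C/K_0$, so in fact $m=\pm1$. Thus the lift of $\ell$ is $d(y,\gamma y)$ on the whole of $\tB_{20}$, which is smooth and positive.

Put $F=\frac12\ell^2$, and trivialize the tangent bundle along the geodesic $\mathsf c$ by parallel transport. For $e\in T_y$, let $J$ be the Jacobi field with $J(0)=e$ and $J(1)=Ae$. The variation formulas for the energy give
\[ dF(e)=\langle\dot{\mathsf c},(A-1)e\rangle,\qquad
\nabla^2F(e,e)=\int_0^1|J'|^2-\langle R(J,\dot{\mathsf c})\dot{\mathsf c},J\rangle . \]
Here $\int|J'|^2\geq|(A-1)e|^2$, $|\dot{\mathsf c}|=\ell$ and $J=e+O(L|e|)$. Taking the trace and using $\Ric=-3g$,
\[ \Delta F\geq|A-1|^2+(3-CL)\ell^2 . \]
As $A$ is a rotation close to the identity, the nonzero singular values of $A-1$ come in pairs. Hence $|\nabla F|^2\leq\frac12|A-1|^2\ell^2$. Since $\Delta\log\ell=\ell^{-2}\Delta F-2\ell^{-4}|\nabla F|^2$, we obtain \eqref{eq:ell1}.

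The lift of $u$ is invariant under $\gamma$, so
\[ dF(\nabla u)=(u\circ\mathsf c)'(1)-(u\circ\mathsf c)'(0)=\int_0^1\nabla^2u(\dot{\mathsf c},\dot{\mathsf c}), \]
which gives \eqref{eq:ell2}.

Finally, $C+\log L(x)-\log\ell$ is a nonnegative superharmonic function on $\tB_{20}$. By \eqref{eq:jet} and interpolation, $\sup_{\tB_1}\ell\geq cL(x)$, so the infimum of this function on $\tB_1$ is bounded. The weak Harnack inequality \cite[Theorem 8.18]{GilTru} bounds its integral on $\tB_3$. Each point of $B(x,r)$ has at least $c/v(x)$ preimages in $\tB_3$, and \eqref{eq:ell3} follows.
\end{proof}

\section{The bottom of the spectrum}\label{sec:spectrum}

In this section we prove the following estimate, which holds whatever the number of collapsed directions.

\begin{prop}\label{prop:gap}
There are universal $\eps>0$ and $R>0$ such that every Lipschitz function $\phi$ supported in $\{\rho\geq R\}$ satisfies $\int|\nabla\phi|^2\geq\frac23\int\phi^2$. Consequently,
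\begin{equation}\label{eq:half}
\int_M v^{-1/2}\leq C\chi .
\end{equation}
\end{prop}

Here and in the next section we use the integrated Bochner formula in the form familiar from the work of Bakry and \'Emery \cite{BakEme85}. If $p=e^\psi$ is a smooth positive function on $M$, multiply
\begin{equation}\label{eq:boch0}
\tfrac12\Delta|\nabla\psi|^2=|\nabla^2\psi|^2+\langle\nabla\psi,\nabla\Delta\psi\rangle-3|\nabla\psi|^2
\end{equation}
by $p$ and integrate. This gives
\begin{equation}\label{eq:boch}
\int p|\nabla^2\psi|^2=3\int p|\nabla\psi|^2+\int\big(\Delta\psi+\tfrac12|\nabla\psi|^2\big)\Delta p .
\end{equation}
The collapsed directions will provide a lower bound for the left hand side.

\subsection*{The case of exact symmetries}
The following calculation is classical, compare \cite{Ron98,NabTia18}.

\begin{lemm}\label{lemm:killing}
Let $X_1,\dots,X_k$ be linearly independent commuting Killing fields on a connected manifold with $\Ric=-3g$. Let $D$ be their Gram determinant, and $\Pi$ the orthogonal projection on the subspace they span. Then $D>0$ almost everywhere. Where $D>0$, we have
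\[ \Delta\log D\geq6k,\qquad\langle\nabla\log D,\nabla u\rangle=2\langle\Pi,\nabla^2u\rangle \]
for every $C^2$ function $u$ invariant under the $X_a$.
\end{lemm}
\begin{proof}
Suppose that $D\equiv0$. After renumbering, on some open set $X_k=\sum_{a\leq j}f_aX_a$, with $j<k$ and $X_1,\dots,X_j$ pointwise independent. The tensor $\sum df_a\otimes X_a$ is skew because the fields are Killing, and $df_a(X_b)=0$ because they commute. Pairing with $X_b$ gives $df_a=0$, which contradicts independence. So the analytic function $D$ is nonzero almost everywhere.

A constant change of basis multiplies $D$ by a constant, so we may suppose the $X_a$ orthonormal at the point considered. The functions $G_{ab}=\langle X_a,X_b\rangle$ are invariant, and $\nabla G_{ab}=-2\nabla_{X_b}X_a$. Hence $\nabla_{X_b}X_a$ is orthogonal to all the $X_c$. As $\nabla X_a$ is skew, we get $|\nabla X_a|^2\geq2\sum_b|\nabla_{X_b}X_a|^2$. Therefore
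\[ \Delta\log D=\sum_a\Delta G_{aa}-\sum_{a,b}|\nabla G_{ab}|^2=\sum_a\big(2|\nabla X_a|^2+6\big)-4\sum_{a,b}|\nabla_{X_b}X_a|^2\geq6k . \]
For the second formula, note that $\nabla\log D=-2\sum\nabla_{X_a}X_a$, while $X_aX_au=0$ gives $\nabla^2u(X_a,X_a)=-\langle\nabla_{X_a}X_a,\nabla u\rangle$.
\end{proof}

\subsection*{The case of the thin part}
We now define a substitute for $\Pi/k$ on $M$. At a point $y$ with $\rho(y)\geq1$, choose nontrivial geodesic loops $\mathsf c_1,\mathsf c_2,\dots$ of length less than $r$, with associated vectors $\xi_1,\xi_2,\dots$, by the following rule: $\xi_j$ has least norm among the vectors $\xi$ whose distance to the span of $\xi_1,\dots,\xi_{j-1}$ is at least $\frac12|\xi|$. Then $L(y)=|\xi_1|\leq|\xi_2|\leq\cdots$. The process stops after at most $20=\dim(T_y\oplus\End T_y)$ steps, and the choices can be made measurably in $y$.

For $K\geq1$, let $k$ be the number of indices with $|\xi_j|\leq KL(y)$. Define $T_K(y)$ to be $\frac1k$ times the orthogonal projection on the span of $\dot{\mathsf c}_1(0),\dots,\dot{\mathsf c}_k(0)$. Thus $T_K\geq0$ and $|T_K|\leq1$. For $K'>K$, let $W_{K,K'}$ be the set of points at which one of the ratios $|\xi_j|/L$ lies in $(K,K']$.

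\begin{lemm}\label{lemm:local}
Given $\delta>0$ and $K\geq1$, there are $K'>K$ and $\eps_1>0$ such that the following holds when $\eps\leq\eps_1$. If $\rho(x)\geq2$ and $u\geq0$ is supported in $B(x,r)$, then
\[ \int\big(\langle T_K,\nabla^2u\rangle+3u\big)\leq\|u\|_{C^{2,1/2}}\Big(\delta v(x)+3\Vol\big(W_{K,K'}\cap B(x,r)\big)\Big). \]
\end{lemm}
The H\"older norm is that of the lift to $\tB_{20}$.
\begin{proof}
Otherwise there is a collapsing sequence, with numbers $K_i'\to\infty$ and functions $u_i$ of norm $1$ which violate the inequality. Write $W_i=W_{K,K_i'}$. The lifts of the $u_i$ converge in $C^2$ to a function $u\geq0$, which is invariant under the fields of $\Lambda$. Let $k$ be the rank of $\Lambda$, and let $D$ and $\Pi$ be associated to a basis of $\Lambda$.

We first claim that if $y\in\tB_4$ and $D(y)>0$, then $T_K(y)\to\Pi(y)/k$ along any subsequence for which $\varpi(y)\notin W_i$. Indeed, after extraction the loops defining $T_K(y)$ give independent fields $X_1,\dots,X_j\in\Lambda$. Suppose $j<k$. Take a large multiple of an element of $\Lambda$ outside their span, and subtract an integral combination of the $X_a$. This produces an element of $\Lambda$ whose 1-jet at $y$ is almost orthogonal to those of the $X_a$. Then $|\xi_{j+1}|=O(L_i)$, which contradicts $\varpi(y)\notin W_i$. So $j=k$, the vectors $X_a(y)$ are a basis of the image of $\Pi(y)$, and the claim follows.

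Next we transfer the integrals to the local cover. Let $\beta\geq0$ be a smooth cutoff, equal to $1$ on $\tB_3$ and supported in $\tB_4$. Let $\beta_i=v_i\varpi_*\beta$, where $\varpi_*$ is the sum over the preimages. By \eqref{eq:count}, the functions $\beta_i$ are bounded in $C^2$, and $\beta_i\geq c$ on $B(x_i,r)$. The weights $w_i=\beta/\max(\beta_i\circ\varpi,c)$ converge uniformly to a weight $w\geq0$. For every function $a$ supported in $B(x_i,r)$,
\begin{equation}\label{eq:unfold}
v_i^{-1}\int_{M_i}a=\int_{\tB_4}w_i\,(a\circ\varpi).
\end{equation}
On $W_i$ we have $|\langle T_K-\Pi/k,\nabla^2u_i\rangle|\leq3$ for large $i$. Elsewhere we use the claim and dominated convergence. The failure of the inequality then gives
\begin{equation}\label{eq:absurd}
\int w\big(\tfrac1k\langle\Pi,\nabla^2u\rangle+3u\big)\geq\delta .
\end{equation}

Let $F=\log(D+\tau)$, with $\tau>0$. An automorphism of $\Lambda$ has determinant $\pm1$, so $F$ is invariant under the isometries $\sigma$ of lemma \ref{lemm:lattice}. By the Arzel\`a--Ascoli theorem, $F\circ\sigma_i-F$ tends to $0$ in $C^2(\tB_4)$, uniformly over the $\sigma_i\in\Gamma_i$ with $\sigma_i(0)\in\tB_{10}$. Hence the averages $F_i=\varpi_*(\beta F)/\varpi_*\beta$, defined on $B(x_i,r)$, satisfy $F_i\circ\varpi-F\to0$ in $C^2$ on the preimage of this ball in $\tB_4$. Apply \eqref{eq:unfold} to $a=\dv(u_i\nabla F_i)$ and pass to the limit. With lemma \ref{lemm:killing}, we obtain
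\[ 0=\int w\big(u\Delta F+\langle\nabla F,\nabla u\rangle\big)\geq2\int w\,\frac D{D+\tau}\big(3ku+\langle\Pi,\nabla^2u\rangle\big), \]
because $F$ is a convex function of $\log D$, with derivative $D/(D+\tau)$. Letting $\tau\to0$ contradicts \eqref{eq:absurd}.
\end{proof}

\subsection*{Proof of proposition \ref{prop:gap}}
Let $H$ be a large constant, and $R=20H+5$. Choose a smooth function $V$ with $0\leq V\leq H$ and $|\nabla V|\leq\frac1{10}$, equal to $H$ on $\{\rho\leq4\}$ and to $0$ on $\{\rho\geq R\}$. If the spectral inequality fails, the first eigenvalue $\lambda$ of $-\Delta+V$ on $M$ is less than $\frac23$. Let $p=e^\psi$ be the square of the first eigenfunction, normalized by $\int p=1$. Then
\[ \int p|\nabla\psi|^2\leq\tfrac83,\qquad\int_{\rho\leq4}p\leq H^{-1},\qquad\Delta\psi+\tfrac12|\nabla\psi|^2=2(V-\lambda). \]
Formula \eqref{eq:boch} gives
\begin{equation}\label{eq:upper}
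\int p|\nabla^2\psi|^2=3\int p|\nabla\psi|^2-2\int p\langle\nabla V,\nabla\psi\rangle\leq8+\tfrac15\sqrt{\tfrac83}<(2.9)^2 .
\end{equation}

Let $\delta>0$, and let $m\geq20/\delta$ be an integer. Put $K_1=1$, and let $K_{j+1}$ be the number $K'$ given by lemma \ref{lemm:local} for $K=K_j$. Take $\eps$ small enough for all $j\leq m$. Each point lies in at most $20$ of the sets $W_{K_j,K_{j+1}}$, so one of them has measure at most $\delta$ for the density $p$. Let $T=T_{K_j}$ be the corresponding tensor.

If $\rho(x_\alpha)\geq3$, the Harnack and Schauder estimates on the local cover give
\[ \|\varphi_\alpha p\|_{C^{2,1/2}}\leq C(H)\inf_{B(x_\alpha,r)}p . \]
Let $\zeta$ be the sum of these $\varphi_\alpha$, so that $\zeta=1$ on $\{\rho\geq4\}$. Applying lemma \ref{lemm:local} to each $\varphi_\alpha p$ and summing,
\[ \int\langle T,\nabla^2(\zeta p)\rangle\leq-3\int\zeta p+C(H)\delta\leq-3+3H^{-1}+C(H)\delta . \]
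On the other hand, $\nabla^2p=p(\nabla^2\psi+d\psi\otimes d\psi)$ and $T\geq0$, so
\[ \langle T,\nabla^2(\zeta p)\rangle\geq-p|\nabla^2\psi|-Cp(1+|\nabla\psi|)\mathbf 1_{\{\rho\leq4\}} . \]
By the Cauchy--Schwarz inequality, we conclude that
\[ \int p|\nabla^2\psi|\geq3-CH^{-1/2}-C(H)\delta . \]
Choose $H$ large, then $\delta$ small, and then $\eps$. This contradicts \eqref{eq:upper} and proves the spectral inequality. From now on $\eps$ and $R$ are fixed universal constants.

For \eqref{eq:half} we use Agmon's argument. Let $\zeta'$ be a $1$-Lipschitz cutoff, equal to $0$ on $\{\rho\leq R\}$ and to $1$ on $\{\rho\geq R+1\}$, and take $\phi=\zeta'v^{-1/4}$. By \eqref{eq:v},
\[ \sqrt{\tfrac23}\,\|\phi\|_{L^2}\leq\|\nabla\phi\|_{L^2}\leq\tfrac45\|\phi\|_{L^2}+\Big(\int_{\rho\leq R+1}v^{-1/2}\Big)^{1/2}. \]
The last integral is at most $C\chi$ by \eqref{eq:nearE}, and $\frac45<\sqrt{\frac23}$. The estimate follows. \qed

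\section{The sharp estimate}\label{sec:entropy}

Consider the functions
\[ \Phi_0=\min\big(\tfrac12\log v,\ \log v+7\rho\big),\qquad
\Psi_0=\begin{cases}\min(\log L,\Phi_0)&\text{if }\rho\geq2,\\ \Phi_0&\text{if }\rho<2.\end{cases} \]
By \eqref{eq:v} and \eqref{eq:L}, both are equal to $\log v+O(1)$ on $\{\rho\leq3\}$, and both have bounded oscillation on the balls of radius $r$. We smooth them by setting $\Phi=\sum\Phi_0(x_\alpha)\varphi_\alpha$ and $\Psi=\sum\Psi_0(x_\alpha)\varphi_\alpha$. These differ from $\Phi_0$ and $\Psi_0$ by bounded functions. They have bounded gradient on $M$, and bounded Hessian on $\{\rho\geq2\}$. We have
\begin{equation}\label{eq:PhiPsi}
\log v-C\leq\Psi\leq\Phi+C,\qquad\Phi\leq C,\qquad\int_Me^{-\Phi}\leq C\chi ,
\end{equation}
where the last estimate comes from \eqref{eq:nearE} and \eqref{eq:half}. The main estimate of the article is the following.

\begin{prop}\label{prop:slab}
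For every $t\in\R$,
\[ S:=\int_M\frac{e^{-\Psi}}{\cosh(\Psi-t)}\leq C\chi . \]
\end{prop}

Only the region where $\Phi-\Psi$ is large needs an argument. Let $b$ be a large universal constant. At a point where $\Phi-\Psi\geq b$, we have $\Psi_0=\log L\leq\Phi_0-b+C$. This forces $v\geq K_0L^2$ and, since $L\geq cv$, also $\rho\geq4$. So lemma \ref{lemm:ell} applies there, and $\Psi=\log L+O(1)$.

Let $\eta$ be a smooth function of $\Phi-\Psi$ with values in $[0,1]$, equal to $0$ when $\Phi-\Psi\leq b$ and to $1$ when $\Phi-\Psi\geq b+1$. It is bounded in $C^2$. Cover its support by balls of radius $r$ and use \eqref{eq:ell3}. For every positive function $a$ with $|\nabla\log a|\leq C$, we get
\begin{equation}\label{eq:compare}
\int_{\supp\eta}|\log\ell-\Psi|\,a\leq C\int_Ma .
\end{equation}

We define
\[ V=e^{\Psi-\Phi},\qquad\mu=\frac{e^{-\Psi}}{S\cosh(\Psi-t)} . \]
The logarithms of these functions have bounded gradient, $V\leq C$, and $V\geq c$ wherever $\eta\neq1$. Let $p=e^\psi$ be the positive solution on $M$ of
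\begin{equation}\label{eq:green}
-\Delta p+Vp=\mu,\qquad\text{so that}\qquad\int Vp=\int\mu=1 .
\end{equation}
One can think of $p$ as the occupation density of a Brownian motion with initial law $\mu$, killed at rate $V$. We shall compare the entropies of the initial law $\mu$ and of the final law $Vp$, relative to the density $e^{-\Psi}$.

\begin{lemm}\label{lemm:grad}
We have $|\nabla\psi|+|\Delta\psi|\leq C$ on $M$, and $\nabla^2\psi$ is bounded in $C^{1/2}$ on $\{\rho\geq3\}$.
\end{lemm}
\begin{proof}
Put $q=\mu/p$, so that $\Delta\psi=V-q-|\nabla\psi|^2$. At a maximum of $|\nabla\psi|$, formula \eqref{eq:boch0} gives
\[ 0\geq\tfrac14\big(|\nabla\psi|^2+q-V\big)^2-3|\nabla\psi|^2+\langle\nabla\psi,\nabla V\rangle+q\langle\nabla\psi,\nabla\psi-\nabla\log\mu\rangle . \]
If $|\nabla\psi|$ is large, the last term is nonnegative and the first one dominates the others. So $|\nabla\psi|\leq C$, and $\log q$ has bounded gradient. Integrating the equation against a Lipschitz cutoff shows that the mean of $q$ on each unit ball is bounded. Hence $q\leq C$, and $\Delta\psi$ is bounded. The last assertion follows from elliptic regularity on the local covers.
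\end{proof}

In particular,
\begin{equation}\label{eq:cut}
(1-\eta)p+p|\nabla\eta|+|\nabla((1-\eta)p)|\leq CVp,\qquad|\Delta(\eta p)|\leq C(\mu+Vp).
\end{equation}
By \eqref{eq:green}, all these quantities have bounded integral. The next lemma says that the motion spends a bounded time at each level of $\Psi$.

\begin{lemm}\label{lemm:time}
For every $s\in\R$ we have $\int_{|\Psi-s|\leq1}p\leq C$. Consequently,
\begin{equation}\label{eq:time}
\int pe^{\Psi/2}\leq C,\qquad\int\frac p{\cosh(\Psi-t)}\leq C .
\end{equation}
\end{lemm}
\begin{proof}
Let $0<\kappa\leq1$, and put $\theta=1/\cosh(\kappa(\Psi-s))$ and $u=\theta\eta p$. By \eqref{eq:cut} and lemma \ref{lemm:grad},
\[ |\nabla u-\theta\nabla p|+|\Delta u|\leq C\kappa\theta p+C(\mu+Vp). \]
Using \eqref{eq:ell1} and then \eqref{eq:compare},
\[ 2\int\theta p-C\leq\int u\,\Delta\log\ell=\int\log\ell\;\Delta u\leq\int\Psi\Delta u+C\kappa\int\theta p+C . \]
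Now $\theta\nabla\Psi=\nabla\Theta$ for a function $\Theta$ with $|\Theta|\leq\pi/\kappa$. Hence
\[ \int\Psi\Delta u=-\int\langle\nabla\Psi,\nabla u\rangle\leq\int\Theta\,\Delta p+C\kappa\int\theta p+C, \]
and $\int|\Delta p|\leq2$ by \eqref{eq:green}. For a small universal $\kappa$ we obtain $\int\theta p\leq C$, which proves the first assertion. The estimates \eqref{eq:time} follow by summing over $s$, since $\Psi\leq C$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:slab}]
We compare the two quantities
\[ I=\int p|\nabla\psi|^2,\qquad J=\int\eta p\,\Delta\log\ell . \]
By \eqref{eq:boch}, lemma \ref{lemm:grad} and $\int|\Delta p|\leq2$,
\begin{equation}\label{eq:I}
\int p|\nabla^2\psi|^2\leq3I+C .
\end{equation}
On the support of $\eta$ we have $\ell\leq L\leq Ce^\Psi$. So \eqref{eq:ell1} and \eqref{eq:time} give
\begin{equation}\label{eq:J}
3\int\eta p\leq J+C .
\end{equation}
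By \eqref{eq:ell2} and lemma \ref{lemm:grad},
\[ |\langle\nabla\log\ell,\nabla\psi\rangle|\leq|\nabla^2\psi|+Ce^{\Psi/2},\qquad|\langle\nabla\log\ell,\nabla\eta\rangle|\leq CV . \]
Integrate by parts in $J$, and use the inequality $a\leq\frac16a^2+\frac32$ together with \eqref{eq:time}, \eqref{eq:I} and \eqref{eq:J}:
\[ J\leq\int\eta p|\nabla^2\psi|+C\leq\frac16\int p|\nabla^2\psi|^2+\frac32\int\eta p+C\leq\frac I2+\frac J2+C . \]
Therefore
\begin{equation}\label{eq:JI}
J\leq I+C .
\end{equation}

We now express both sides through $\mu$ and $Vp$. First,
\[ I=\int\langle\nabla p,\nabla\psi\rangle=\int\psi\,(\mu-Vp). \]
Next, by \eqref{eq:compare} and \eqref{eq:cut},
\[ J=\int\log\ell\;\Delta(\eta p)=-\int\langle\nabla\Psi,\nabla(\eta p)\rangle+O(1)=-\int\Psi\,(\mu-Vp)+O(1). \]
So \eqref{eq:JI} becomes
\[ \int(\psi+\Psi)\,Vp\leq\int(\psi+\Psi)\,\mu+C . \]
Both $Vp$ and $\mu$ are probability densities. Jensen's inequality, with \eqref{eq:PhiPsi} and \eqref{eq:time}, gives
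\begin{align*}
\int(\psi+\Psi)\,Vp&\geq-\log\int e^{-\psi-\Psi}Vp=-\log\int e^{-\Phi}\geq-\log(C\chi),\\
\int(\psi+\Psi)\,\mu&\leq\log\int e^{\psi+\Psi}\mu=\log\Big(\frac1S\int\frac p{\cosh(\Psi-t)}\Big)\leq\log\frac CS .
\end{align*}
Hence $S\leq C\chi$.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo:2}]
Let $x$ belong to the set in the statement. Then $\Psi(x)\leq\log v(x)+C(\delta)$: this follows from lemma \ref{lemm:content} if $\rho(x)\geq3$, and from the definition of $\Phi_0$ otherwise. With \eqref{eq:v} and \eqref{eq:PhiPsi}, we get $|\Psi-\log t|\leq C(\delta)$ on $B(x,\frac12)$. This ball has volume at least $ct$, so
\[ \int_{B(x,1/2)}\frac{e^{-\Psi}}{\cosh(\Psi-\log t)}\geq c(\delta). \]
By proposition \ref{prop:slab}, a maximal $1$-separated family of such points has at most $C(\delta)\chi$ elements.
\end{proof}

\section{The obstruction}\label{sec:obstruction}

We now prove theorem \ref{theo:1}. The hypothesis implies that $Y$ is orientable. We shall represent a multiple of its fundamental class by ideal simplices, and use theorem \ref{theo:2} to cut this cycle into two pieces along few faces. The use of ideal simplices is due to Thurston \cite{Thu79}, and that of coverings by sets with amenable fundamental group to Gromov \cite{Gro82}. See also \cite{DelPot13}, where volumes of hyperbolic 3-manifolds are bounded by means of complexes with elementary stabilizers.

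A virtually nilpotent subgroup of $\pi_1Y$ is trivial or infinite cyclic, and fixes a point of $\partial\Hyp^3$. If the Einstein constant of $M$ is nonnegative, then $\pi_1M$ is virtually abelian by the theorem of Cheeger and Gromoll. In that case $f$ factors up to homotopy through a circle, contrary to the hypothesis. So we may assume $\Ric=-3g$.

We need two further results.
\begin{itemize}
\item The Margulis lemma under a lower Ricci bound \cite{KapWil11,BreGreTao12}: there is a universal $a\in(0,\frac1{10})$ such that the image of $\pi_1B(x,10a)$ in $\pi_1M$ is virtually nilpotent for all $x$.
\item The bound of Urysohn width by Hausdorff content \cite{LLNR22,Pap20}: there is a universal $\delta_0>0$ with the following property. If all the balls of radius $a$ of a compact metric space have 3-dimensional Hausdorff content less than $\delta_0a^3$, then this space has a continuous map to a 2-dimensional polyhedron whose fibers have diameter less than $2a$. It then has a finite open covering of multiplicity at most $3$ by sets of diameter less than $2a$.
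\end{itemize}
Let $\{y_j\}$ be a maximal $a$-separated set in $M$, and let $\cN$ be the nerve of the covering by the balls $U_j=B(y_j,3a)$. Each vertex of $\cN$ lies in boundedly many simplices.

\subsection*{The volume cocycle}
Consider the flat bundle over $M$ with fiber $\Hyp^3\cup\partial\Hyp^3$ and holonomy $f_*$. By the Margulis lemma, it has over each ball $B(y_j,10a)$ a flat section $\zeta_j$ with values in $\partial\Hyp^3$. If $(j_0,\dots,j_q)$ is a simplex of $\cN$, the corresponding sections are all defined on the connected set $U_{j_0}$. They determine an ideal simplex $(\zeta_{j_0},\dots,\zeta_{j_q})$ of $\Hyp^3$, well defined up to the action of $\pi_1Y$ and compatible with taking faces.

For $q=2$ or $3$, project this oriented simplex to $Y$ as a current of finite mass. The result is zero if the simplex is degenerate. Extending by linearity, we obtain a map $\omega$ on the integral 2-chains and 3-chains of $\cN$ which commutes with the boundary operators. If $\sigma$ is a 3-simplex, then $\omega(\sigma)$ is an integer valued function of bounded variation on $Y$, nonzero on a set of volume at most $C$. Its derivative is carried by the images of four ideal triangles, each of area at most $\pi$.

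\begin{lemm}\label{lemm:class}
The cochain $\sigma\mapsto\int_Y\omega(\sigma)$ is a \v Cech cocycle, and represents the pullback by $f$ of the volume class of $Y$.
\end{lemm}
\begin{proof}
The signed volume of a geodesic simplex with vertices in $\Hyp^3\cup\partial\Hyp^3$ is an invariant alternating cocycle. So any open covering of $M$ with a flat section over each of its sets defines a \v Cech 3-cocycle with locally constant values. Two such coverings define the same class in $H^3(M,\R)$, since both cocycles are restrictions of the one defined by their union. Now take the open stars of a fine triangulation of $M$, with the sections given by the images of the vertices under a lift of $f$. The cocycle is then the integral of the volume form over the straightening of $f$, which represents the required class.
\end{proof}

\subsection*{Choice of a cycle}
Let $\delta=\delta_0a^3/8$, and let $\Omega$ be the set of points $x$ with $\cH^3_\infty(B(x,1))\geq\delta$.

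\begin{lemm}\label{lemm:cycle}
There is an integral 3-cycle $z$ of $\cN$, with all its vertices within distance $3$ of $\Omega$, such that $\omega(z)$ is a nonzero constant function on $Y$.
\end{lemm}
\begin{proof}
Let $M'=\{d(\cdot,\Omega)\geq1\}$, with the distance of $M$. Its balls of radius $a$ have content less than $8\delta$, the factor $8$ allowing the centers of the covering balls to be moved into $M'$. So $M'$ has a finite open covering of multiplicity at most $3$ by sets of diameter less than $2a$. Each of these sets lies in some $U_j$. Grouping the terms of a partition of unity, we obtain a partition of unity on $M'$ subordinate to $(U_j)$, with at most three nonzero terms at each point.

Interpolate linearly, across $\{1\leq d(\cdot,\Omega)\leq2\}$, between this partition and an arbitrary partition of unity on $M$ subordinate to $(U_j)$. The resulting map $M\to\cN$ takes its values in the subcomplex $\cN'$ made of the 2-skeleton and of the simplices with all vertices within distance $3$ of $\Omega$.

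By lemma \ref{lemm:class} and the hypothesis on $f$, the volume cocycle pulls back to a nonzero class on $M$. Hence it is nonzero on some integral 3-cycle $z$ of $\cN'$. The function $\omega(z)$ is constant because $\partial z=0$, and its integral is nonzero.
\end{proof}

We have no control on the coefficients of $z$, so the rest of the argument uses only supports.

\subsection*{Proof of theorem \ref{theo:1}}
Define the level of a simplex of $z$ as the integer part of the minimum of $\log v$ on its vertices. By \eqref{eq:v}, two simplices with a common face have levels differing by at most $C$. A simplex of level $n$ lies within bounded distance of a point $x\in\Omega$ with $|\log v(x)-n|\leq C$. So by theorem \ref{theo:2}, there are at most $C\chi(M)$ simplices of each level.

Let $z_n$ be the part of $z$ made of the simplices of level at most $n$, and set
\[ u_n=\omega(z_n),\qquad Y_n=\{u_n\neq0\}\subset Y . \]
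Up to null sets, $Y_n$ is empty for $n$ very negative and equal to $Y$ for $n$ large. The function $u_{n+1}-u_n$ is a combination of at most $C\chi(M)$ functions $\omega(\sigma)$, so
\begin{equation}\label{eq:step}
|\Vol Y_{n+1}-\Vol Y_n|\leq C\chi(M).
\end{equation}

Since $\partial z=0$, each triangle of $\partial z_n$ is a face of a simplex of level at most $n$ and also of a simplex of level greater than $n$. There are at most $C\chi(M)$ such triangles. So the derivative of $u_n$ is carried by a set $\Sigma_n$ of area at most $C\chi(M)$. By the coarea formula, the perimeter measures of the sets $\{u_n\geq1\}$ and $\{u_n\leq-1\}$ are also carried by $\Sigma_n$. These are the area measures of their reduced boundaries \cite[Theorems 3.40 and 3.59]{AFP00}. Hence $Y_n$ has perimeter at most $2\,\mathrm{Area}(\Sigma_n)\leq C\chi(M)$.

If some $Y_n$ has volume between $\frac13\Vol Y$ and $\frac23\Vol Y$, we conclude that $\frac13h(Y)\Vol Y\leq C\chi(M)$. If not, \eqref{eq:step} gives $\frac13\Vol Y\leq C\chi(M)$. This also suffices, because $Y$ contains an embedded ball of universal radius, so that $h(Y)\leq C$. \qed

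\section{Examples}\label{sec:examples}

Let $(Y_j)$ be a sequence of distinct congruence covers of a closed oriented arithmetic hyperbolic 3-manifold. Their first eigenvalues are bounded below \cite{Clo03}, hence so are their Cheeger constants, by Buser's inequality \cite{Bus82}. Therefore $h(Y_j)\Vol(Y_j)\to\infty$. There are such sequences made of rational homology spheres \cite{CalDun06,BosEll06}.

\begin{prop}\label{prop:ex}
Let $N$ be a closed connected smooth 4-manifold. For all large $j$, no closed 4-manifold homotopy equivalent to $(S^1\times Y_j)\# N$ has an Einstein metric.
\end{prop}
\begin{proof}
The Euler characteristic is $\chi(N)-2$, independently of $j$. Collapsing the summand $N$ and projecting to $Y_j$ gives a map which has degree one on a slice $\{\theta\}\times Y_j$. It is therefore nonzero on $H^3(Y_j,\R)$, and theorem \ref{theo:1} applies.
\end{proof}

Take $N=k(S^2\times S^2)$ with $k\geq2$, as in \eqref{eq:ex}. These manifolds are spin, with Euler characteristic $2k$ and signature $0$, so the Hitchin--Thorpe inequality is strict. They are connected sums of manifolds with circle actions, so their minimal entropy and simplicial volume vanish \cite{PatPet03}. For either orientation they are connected sums of two manifolds with $b_+>0$, so their Seiberg--Witten invariants vanish. The same vanishing holds on all their finite covers. Finally, when the $Y_j$ are rational homology spheres, all these manifolds have the same rational cohomology ring.

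\end{document}
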